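\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{pf}[1][Proof]{\medskip\noindent{\bf #1:} }{ $\diamond$\medskip}

\begin{document}

\title[Optimal linearization of commuting germs]{The optimal arithmetic condition for linearizing any number of commuting holomorphic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\ge2$ and let $1,\alpha_1,\dots,\alpha_N$ be linearly independent over the rationals. We find the exact arithmetic condition under which every $N$-tuple of commuting germs of holomorphic diffeomorphisms of $(\bbC,0)$ with rotation numbers $\alpha_1,\dots,\alpha_N$ is linearizable. The condition is defined by a recursion over the subgroups of $\bbZ+\bbZ\alpha_1+\dots+\bbZ\alpha_N$, and is much weaker than the known conditions of Brjuno type. It depends on $N$ in an essential way. For vectors in general position whose small divisors are regularly spaced and of size $\exp(-e^{q\varphi(q)})$, it is the convergence of $\sum_n\varphi(A_{N+1}(n))$, where $A_{N+1}$ is the function of level $N+1$ in the Ackermann hierarchy.

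\smallskip
\begin{center}{\em AMS Subject Classification: 37F50}\end{center}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a single germ $f(z)=e^{2\pi i\alpha}z+O(z^2)$ with irrational rotation number $\alpha$, the arithmetic of the linearization problem is settled. Let $q_n$ be the denominators of the convergents of $\alpha$. Improving on Siegel \cite{Si}, Brjuno \cite{Br} proved that $f$ is analytically conjugate to a rotation when $\sum q_n^{-1}\log q_{n+1}<+\infty$. Yoccoz \cite{Y} constructed a nonlinearizable germ for every other $\alpha$. For germs without small periodic orbits, P\'erez-Marco \cite{PM1} showed that the exact condition is $\sum q_n^{-1}\log\log q_{n+1}<+\infty$.

The corresponding problem for $N$ commuting germs goes back to Moser \cite{Mo}, who obtained simultaneous linearization under a simultaneous Diophantine condition (see \cite{FK} for the global theory on the circle). P\'erez-Marco \cite{PM2} showed that some arithmetic condition is needed. Sufficient conditions of Brjuno type were given by DeLatte \cite{De}, by Biswas \cite{Bi}, who extended Yoccoz' renormalization to commuting germs, and by Raissy \cite{Rai}. These works leave open which condition is optimal.

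We answer this question for every $N\ge2$. Throughout, $1,\alpha_1,\dots,\alpha_N$ are linearly independent over $\bbQ$. The arithmetic function $\cA(\alpha_1,\dots,\alpha_N)$ is defined in the next section.

\begin{theorem}\label{suff}
If $\cA(\alpha_1,\dots,\alpha_N)<+\infty$, then any commuting germs $f_1,\dots,f_N$ with rotation numbers $\alpha_1,\dots,\alpha_N$ are simultaneously linearizable.
\end{theorem}

\begin{theorem}\label{nec}
If $\cA(\alpha_1,\dots,\alpha_N)=+\infty$, then there are commuting germs $f_1,\dots,f_N$ with rotation numbers $\alpha_1,\dots,\alpha_N$ which are not linearizable.
\end{theorem}

The mechanism is the following. Lift the germs to an upper half-plane, where they generate a group isomorphic to $\bbZ^{N+1}$. At a good simultaneous approximation with denominator $q$, a subgroup of corank one acts close to the identity, and renormalization loses some height $H$. We show that, unless the germs are linearizable, $qH$ is at most the double logarithm of the inverse of the small divisor, up to a constant. We also show that after renormalization this subgroup acts on a half-plane which reaches down to a depth exponential in $qH$. The full group can lose no more height until the subgroup has lost all of this depth through small divisors of its own. Those losses create still deeper subgroups of smaller rank, and so on down to rank two. The function $\cA$ records whether this process can accumulate an infinite height.

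A recursion of depth $N$ is inherent in the problem, as the next result shows. Let $\varphi:[1,\infty)\to(0,1]$ be nonincreasing, with $q^{1/4}\varphi(q)$ nondecreasing. We say that $(\alpha_1,\dots,\alpha_N)$ has \emph{type} $\varphi$ if the following hold for some constant $C$.
\begin{itemize}
\item[(T1)] There are integers $Q_1<Q_2<\cdots$ with $Q_{n+1}\le\exp\exp(CQ_n)$ and
$$\max_j\dist(Q_n\alpha_j,\bbZ)\le\exp\big(-e^{Q_n\varphi(Q_n)}\big).$$
\item[(T2)] If $\lambda_1,\lambda_2$ are independent integer combinations of $1,\alpha_1,\dots,\alpha_N$ with coefficients bounded by $B\ge2$, then for all real $q\ge1$
$$\dist\big((q\lambda_1,q\lambda_2),\bbZ^2\setminus\{0\}\big)\ge\exp\big(-e^{B^Cq\varphi(q)}\big).$$
\end{itemize}
Define the Ackermann functions by $A_2(n)=2^n$ and $A_{r+1}(n)=A_r^{\circ n}(1)$.

\begin{theorem}\label{ack}
For each $N\ge2$ and each $\varphi$ there are vectors $(\alpha_1,\dots,\alpha_N)$ of type $\varphi$. For such a vector, all commuting germs with these rotation numbers are linearizable if and only if
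$$\sum_{n\ge1}\varphi\big(A_{N+1}(n)\big)<+\infty.$$
\end{theorem}

For example, fix $m\ge3$ and take $\varphi$ with $\varphi(A_m(n))\asymp1/n$. Then linearizability is guaranteed exactly when $N\ge m$. Thus, for small divisors of the same size, each additional germ can change the answer.

Vectors of type $\varphi$ violate the simultaneous Brjuno condition of \cite{Rai}. They also violate the Brjuno-type condition of \cite{Bi}, which gives a uniform lower bound for the Siegel disk. Indeed, compose rotations by multiples of $1/Q_n$ with short-time maps of the field $2\pi iz(1+cz^{Q_n})\partial_z$, where $c$ is large. This gives commuting maps with the given rotation numbers, univalent on the unit disk, with periodic orbits arbitrarily close to $0$. In particular Theorem \ref{suff} cannot include a bound for the Siegel disk.

We use the uniformizing maps and the idea of inverse renormalization by gluing from \cite{Y}, and the Gauss map and simultaneous renormalization from \cite{Bi}. The model $\log(e^\zeta-1)$ in Section 5 is a tube-log Riemann surface, of the kind introduced in \cite{PM1,PM2}. The rigidity argument in Lemma \ref{cyl}(b) is modelled on the classical one for centralizers of parabolic germs. The main new ingredients are the depth estimate (Proposition \ref{jump}) and the recursion of Sections 4 and 5. Theorem \ref{ack} and a comparison with the classical series are proved in the appendix.

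\section{Ladders and the function $\cA$}

Let $\Gamma=\bbZ+\bbZ\alpha_1+\dots+\bbZ\alpha_N\subset\bbR$, a group of rank $d=N+1$. The \emph{norm} $\|\lambda\|$ of $\lambda\in\Gamma$ is the largest modulus of its integer coordinates, while $|\lambda|$ is its absolute value as a real number. For a subgroup $\Lambda$ put
$$|\Lambda|=\sup_{\lambda\in\Lambda\setminus\{0\}}|\lambda|/\|\lambda\|,$$
with $|\Lambda|=0$ if $\Lambda=0$. Put $L(q)=\exp(q^{1/4})$, and call $\lambda$ \emph{$q$-short} if $\|\lambda\|\le L(q)$. A \emph{splitting} of $\Lambda$ at the \emph{frequency} $q>0$ is a decomposition
$$\Lambda=\bbZ q^{-1}\oplus\Lambda'$$
in which $q^{-1}$ and some basis of $\Lambda'$ are $q$-short.

A \emph{ladder} $\sigma:\Lambda\to\Lambda'$ goes from a subgroup $\Lambda$, its source, to a smaller subgroup $\Lambda'$, its target. It has a \emph{gain} $H$, a \emph{depth} $D$, a \emph{start} $s$ and an \emph{end} $\bar s$. We write $\sigma\prec\tau$ if $s(\tau)\ge\exp(\bar s(\sigma)^3)$. Ladders are generated by four rules.

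\begin{itemize}
\item[(L1)] \emph{Rungs.} A splitting $\Lambda=\bbZ q^{-1}\oplus\Lambda'$ and a number $H$ with
$$q^{-1/2}\le H\le q,\qquad|\Lambda'|\le\exp(-e^{qH})$$
give a ladder $\Lambda\to\Lambda'$ with gain $H$, depth $e^{qH}$ and $s=\bar s=q$.
\item[(L2)] \emph{Terminal rungs.} A splitting $\Lambda=\bbZ q^{-1}\oplus\bbZ\lambda$ of a group of rank two and a number $H$ with $1\le H\le q$ and $|\lambda|\le e^{-qH}$ give a ladder $\Lambda\to0$ with gain $H$, depth $1$, $s=q$ and $\bar s=1/|\lambda|$.
\item[(L3)] \emph{Products.} If $\sigma:\Lambda\to\Lambda'$ and $\tau:\Lambda'\to\Lambda''$ satisfy $\sigma\prec\tau$ and $H(\tau)\ge D(\sigma)$, then $\sigma\tau:\Lambda\to\Lambda''$ is a ladder with gain $H(\sigma)$ and depth $D(\tau)$.
\item[(L4)] \emph{Sums.} Let $\sigma_1\prec\dots\prec\sigma_n$ be ladders $\Lambda\to\Lambda'$, and put $D=\exp(\bar s(\sigma_n)^3)$. If $|\Lambda'|\le e^{-D}$, their sum is a ladder $\Lambda\to\Lambda'$ with gain $\sum H(\sigma_j)$ and depth $D$.
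\end{itemize}
A product or a sum starts with its first term and ends with its last. We always have $D\le\exp(\bar s^{\,3})$, and $D\ge\exp(\sqrt{\bar s})$ if the target is nonzero. We define
$$\cA(\alpha_1,\dots,\alpha_N)=\lim_{s\to+\infty}\ \sup\{H(\sigma)\ :\ \sigma:\Gamma\to0,\ s(\sigma)\ge s\},$$
where $\sup\emptyset=0$. By (L4) the value is either $0$ or $+\infty$. So finiteness of $\cA$ is the analogue of the Cauchy criterion for the Brjuno series.

From now on $C$ and $c$ denote positive constants depending only on the rotation numbers. All frequencies, and the times of Section 3, are assumed larger than such a constant.

We use freely the polynomial bounds of integer linear algebra. In a basis of $\Lambda$ of norm at most $B\ge2$, the coordinates of $\lambda\in\Lambda$ are at most $B^C\|\lambda\|$. Kernels, intersections and complements of direct summands defined by integers bounded by $B$ have bases of norm at most $B^C$.

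\begin{lemma}\label{split}
Let $\Lambda$ have a basis of norm at most $B\ge 2$. Let $k:\Lambda\to\bbZ$ be a homomorphism with image $g\bbZ$, $g\ge1$, such that $|Q\lambda-k(\lambda)|\le\delta\|\lambda\|$ on $\Lambda$, where $\delta\le e^{-Q}$. If $Q/g$ is large and at least $B$, there is a splitting $\Lambda=\bbZ q^{-1}\oplus\ker k$ with $Q/(2g)\le q\le2Q/g$, and $|\ker k|\le\delta/Q$.
\end{lemma}

\begin{pf}
The values of $k/g$ on the basis are at most $CBQ/g$. Hence there are an element $\gamma$ with $k(\gamma)=g$ and a basis of $\ker k$, all of norm at most $(Q/g)^C$. Then $|Q\gamma-g|\le1/2$, and we take $q=1/\gamma$. The bound for $|\ker k|$ is immediate.
\end{pf}

\section{Renormalization}

We write $T_\lambda(z)=z+\lambda$, $\bbD_r=\{|z|<r\}$, $\bbD=\bbD_1$, $\bbH_y=\{\Im z>y\}$ and $S(a,y)=\{|\Re z|<a,\ \Im z>y\}$. An estimate for a map on a domain includes the assertion that the map extends holomorphically to that domain.

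\subsection{Actions and uniformizing maps}

An \emph{action} is a family $F=(F_\lambda)_{\lambda\in\Gamma}$ of maps, each holomorphic on some upper half-plane, with the following properties: $F_\lambda-T_\lambda\to0$ as $\Im z\to+\infty$; $F_\lambda\circ F_\mu=F_{\lambda+\mu}$ near $+i\infty$; and $F_\gamma=T_\gamma$ for some $\gamma\in\Gamma\cap(0,1]$, called a \emph{period}. The functions $F_\lambda-T_\lambda$ are then $\gamma$-periodic. If one of them is bounded by $M$ on a vertical half-strip of width greater than $\gamma$ with base at height $y$, the Schwarz lemma gives
\begin{equation}\label{schwarz}
|F_\lambda(z)-T_\lambda(z)|\le Me^{-2\pi(\Im z-y)/\gamma}\qquad\text{on }\bbH_y.
\end{equation}

A \emph{conjugacy} from $G$ to $F$ is a holomorphic map $\Psi$, defined on some $S(a,y(a))$ for every $a$, such that $\Psi-\id\to0$ at the top of each of these half-strips and $\Psi\circ G_\lambda=F_\lambda\circ\Psi$. An action is \emph{linearizable} if it is conjugate to $(T_\lambda)$. Lifting by $e^{2\pi iz}$ identifies commuting germs with rotation numbers $\alpha_1,\dots,\alpha_N$ with actions of period $1$, and the two notions of linearizability agree.

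The following form of Yoccoz' uniformization changes the period.

\begin{lemma}\label{period}
Let $F$ be an action, $\mu\in\Gamma$, $0<\mu\le\eta\le1$ and $a\ge1$. Suppose that $|F_\mu-T_\mu|\le\delta\mu$ on $\bbH_y$, with $a\delta\le c\eta$. Then there are an action $G$ of period $\mu$ and a conjugacy $\Psi$ from $G$ to $F$ with
$$|\Psi-\id|+\eta|\Psi'-1|\le Ca\delta\qquad\text{on }S(a,y+4\eta).$$
\end{lemma}

\begin{pf}
Let $g=F_\mu-T_\mu$. By \eqref{schwarz}, $|g|/\mu$ and $|g'|$ are at most $C\delta e^{-(\Im z-y)}$ on $\bbH_{y+\eta}$. Put $J(iv+s\mu)=iv+s\mu+sg(iv)$ for $0\le s\le1$. Extend $J$ to $S(2a,y+2\eta)$ by $J\circ T_\mu=F_\mu\circ J$. Then $|J-\id|\le Ca\delta e^{-(\Im z-y)}$. The Beltrami coefficient $\nu$ of $J$ is $\mu$-periodic and bounded by $C\delta e^{-(\Im z-y)}$. Extend it by zero to the cylinder $\bbC/\mu\bbZ$.

Let $\mathcal S$ be the Beurling transform of the cylinder. Its $L^p$ norms are independent of $\mu$, by scaling. The Neumann series solves $\omega=\nu+\nu\mathcal S\omega$ with $\|\omega\|_p\le C\delta\mu^{1/p}$ for $p=2,4$, and the equation then gives $\|\omega\|_1\le C\delta\mu$. The map
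$$W=\id+\omega*\mu^{-1}\big(\cot(\pi z/\mu)+i\big)$$
solves the Beltrami equation and commutes with $T_\mu$. The kernel is at most $C/\mu+C/|z|$ for $|\Re z|\le\mu/2$, and tends to $0$ at $+i\infty$. Hence $|W-\id|\le C\delta$ and $W-\id\to0$ at $+i\infty$.

So $\Psi=J\circ W^{-1}$ is holomorphic, $\Psi\circ T_\mu=F_\mu\circ\Psi$, and the estimate follows from Cauchy's inequality. The maps $G_\lambda=\Psi^{-1}\circ F_\lambda\circ\Psi$ commute with $T_\mu$, so they extend to half-planes.
\end{pf}

\subsection{Iterating the renormalization}

A \emph{state} $X$ consists of an action $F$, a direct summand $\Lambda$ of $\Gamma$ of rank at least $3$, a basis $\gamma,\lambda_1,\dots,\lambda_r$ of $\Lambda$, and a real number $y=y(X)$. We require that $\gamma$ is a period of $F$ and that, with $t=1/\gamma$,
$$|\lambda_j|\le\gamma/2,\qquad\|\gamma\|,\|\lambda_j\|\le t^3,\qquad|F_{\lambda_j}-T_{\lambda_j}|\le1\ \text{ on }\bbH_y.$$
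We call $t$ the \emph{time}, $y$ the \emph{level} and $K=\bbZ\lambda_1+\dots+\bbZ\lambda_r$ the \emph{kernel} of $X$. We put $\eta=t^{-1/2}$. Using \eqref{schwarz} and composing the basis elements, we get
\begin{equation}\label{short}
|F_\lambda-T_\lambda|\le e^{-\sqrt t}\quad\text{on }\bbH_{y+\eta},\quad\text{for all $t$-short }\lambda\in\Lambda.
\end{equation}
For a $t$-short $\mu\in\Lambda$ with $0<\mu\le\gamma/2$, let $h(X,\mu)$ be the least $h\ge y+\eta$ such that $|F_\mu-T_\mu|\le\mu/10$ on $\bbH_h$.

A \emph{transition} of \emph{height} $h=h(X,\mu)$ leads from $X$ to a state $X'$ whose period is such an element $\mu$. It comes with a conjugacy $\Psi$ from the action of $X'$ to that of $X$, and we require
$$|\Psi-\id|+|\Psi'-1|\le e^{-\sqrt t}\ \text{ on }S(2,h+10\eta),\qquad y(X')\le h+10\eta.$$
Lemma \ref{period}, applied on $\bbH_{h+\eta}$, always provides such a conjugacy, with the estimate valid on $S(3,h+5\eta)$.

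The basic transition is the \emph{step}. Let $\mu=\max|\lambda_j|$, change the period to $\mu$, and reduce the other basis elements, including $\gamma$, modulo $\mu$. This is the Gauss map of \cite{Bi}, always applied to the largest fraction. The time is multiplied by $\gamma/\mu\ge2$, and the largest norm by at most $\gamma/\mu+3/2\le(\gamma/\mu)^2$. By \eqref{short} we obtain a state with the same group $\Lambda$ and with level $h+10\eta$.

The \emph{orbit} of $X$ is the sequence of states obtained by steps. The \emph{gain} of $X$ is $\Delta=h-y$, where $h$ is the height of its step, and $X$ is a \emph{jump} if $\Delta\ge t^{-1/3}$. Since the times at least double, the total increase of the level along an orbit, apart from the gains of jumps, is small.

The same algorithm produces bases of $\Gamma$ as in the definition of a state, with $t$ arbitrarily large. By Lemma \ref{period}, every action is therefore conjugate to the action of a state with $\Lambda=\Gamma$.

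\begin{lemma}\label{bounded}
If the levels along the orbit of a state are bounded, its action $F$ is linearizable.
\end{lemma}

\begin{pf}
The composite conjugacies $\Psi_n$ from the $n$th action to $F$ are close to the identity on a fixed half-strip $S(1,y)$. Let $\Psi$ be a limit. For $|\lambda|<1/10$ the functions $\Psi_n^{-1}F_\lambda\Psi_n-T_\lambda$ are bounded on a fixed half-strip, so they tend to $0$ by \eqref{schwarz}. Hence $\Psi\circ T_\lambda=F_\lambda\circ\Psi$ for these $\lambda$, which generate $\Gamma$. In particular $\Psi-\id$ is periodic and bounded, so $\Psi$ is a conjugacy after a translation.
\end{pf}

A \emph{chain} is a sequence of transitions. The next lemma says that the heights met along a chain hardly depend on the chain.

\begin{lemma}\label{compare}
Let $X_0,\dots,X_n$ be a chain, with times $t_0,\dots,t_n$. Let $G$ be an action with a period at most $t_n^{-2/3}$. Let $\psi$ be a conjugacy from the action of $X_0$ to $G$ with $|\psi-\id|+|\psi'-1|\le1/100$ on $S(1,b)$, where $b\ge y(X_0)$. Then all the heights in the chain are at most $b+Ct_0^{-1/2}$.
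\end{lemma}

\begin{pf}
Put $\eta_m=t_m^{-1/2}$, $b_m=b+12\sum_{j<m}\eta_j$ and $a_m=1-\sum_{j<m}\eta_j$. Let $\psi_m$ be the composite conjugacy from the action $F$ of $X_m$ to $G$. We show by induction that $y(X_m)\le b_m$ and that $|\psi_m-\id|+|\psi_m'-1|\le1/50$ on $S(a_m,b_m)$.

Let $\mu=1/t_{m+1}$ and $z\in S(1/2,b_m+2\eta_m)$. By \eqref{short}, $G_\mu=\psi_mF_\mu\psi_m^{-1}$ is within $1$ of $T_\mu$ on the vertical half-strip of width $\eta_m/2$ whose base is centred at $\psi_m(z)-i\eta_m/2$. The period of $G$ is at most $\mu^{2/3}$, while $\eta_m\ge\mu^{1/2}$. So \eqref{schwarz} gives $|G_\mu-T_\mu|\le\mu/100$ at $\psi_m(z)$, whence $|F_\mu(z)-z-\mu|\le\mu/10$. The height of the transition is therefore at most $b_m+2\eta_m$. The induction hypothesis for $m+1$ follows from the definition of a transition.
\end{pf}

If $X$ is reached by a chain from $X_0$, its \emph{ceiling} $\hat y(X)$ is the maximum of $y(X_0)$ and of the heights in the chain. The composite conjugacy and its inverse are close to the identity on $S(1,\hat y(X)+Ct_0^{-1/2})$. So for two chains issuing from $X_0$, Lemma \ref{compare} gives
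\begin{equation}\label{ceil}
t(X)\le t(X')\quad\Longrightarrow\quad\hat y(X)\le\hat y(X')+Ct_0^{-1/2}.
\end{equation}

\subsection{Cylinders along paths}

A map close to the identity can be uniformized along any path which is transverse to its orbits.

\begin{lemma}\label{cyl}
Let $F$ be an action, and let $\mu=\lambda_1,\lambda_2,\dots,\lambda_r\in\Gamma$ be independent, with $r\ge2$ and $|\lambda_j|\le\mu\le 1$. Put $g_j=F_{\lambda_j}-\id$ and $g=g_1$. Suppose that $|g_j|\le\delta\rho$ on $\bbH_{b-2\rho}$ for all $j$. Let $w(v)=x(v)+iv$, where $x$ vanishes for $v\ge0$ and is $\beta$-Lipschitz, $\beta\ge1$, with $\beta\delta$ small. Let $z(v)\in\bbH_b$, $-\ell<v<+\infty$, be a solution of $dz=g(z)\,dw$ which tends to $+i\infty$ with $v$. Then:
\begin{itemize}
\item[(a)] $|g_j|\le3|g|$ along the path.
\item[(b)] If $\ell=+\infty$, then $F$ is linearizable.
\item[(c)] If $0<\ell<+\infty$, the cylinder obtained by gluing the path to its image under $F_\mu$ is uniformized by a conjugacy $\Phi$ from $F$ to an action $G$ of period $\mu$, and $|G_{\lambda_j}-\id|\le5\mu$ above the height $\Im\Phi(z(0))-\mu(\ell/2-C)$.
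\end{itemize}
\end{lemma}

\begin{pf}
We have $|g_j'|\le\delta$ on $\bbH_{b-\rho}$. Let $B$ be a large absolute constant, and extend $x$ by a constant below $-\ell$. The solution continues to a holomorphic solution $z=\Sigma(w)$, with values in $\bbH_{b-\rho/2}$, on
$$\{|\Re w-x(\Im w)|<B\beta,\ \Im w>-\ell-B\}.$$
The functions $\theta_j=(g_j/g)\circ\Sigma$ satisfy
\begin{equation}\label{ratio}
|\theta_j'|\le\delta(1+|\theta_j|).
\end{equation}
Wherever $|\theta_j|\le4$, the map $F_{\lambda_j}$ lifts through $\Sigma$ to
$$\tilde F_j(w)=w+\int_z^{z+g_j(z)}\frac{dz'}{g(z')}=w+\theta_j(w)(1+O(\delta)),\qquad z=\Sigma(w).$$
In particular $\tilde F_1=T_1+O(\delta)$ and $\tilde F_1'=1+O(\delta)$.

Since $\beta\delta$ is small, the map $w(v)+s\mapsto(1-s)w(v)+s\tilde F_1(w(v))$, $0\le s\le1$, is $2$-quasiconformal. Gluing the curve $w(v)$ to its image thus gives a cylinder $\mathcal C$ which is $2$-quasiconformally equivalent to $\{\Im w>-\ell-B\}/\bbZ$. Uniformize $\mathcal C$ and extend by the dynamics. This gives a map $\tilde\Phi$ with $\tilde\Phi\circ\tilde F_1=\tilde\Phi+1$, univalent on the disks of radius $B/4$ centred at the points $w(v)$, $v>-\ell$. By Koebe's theorem, $|\tilde\Phi'-1|\le1/10$ within distance $10$ of these points.

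Near $+i\infty$, the map $\Phi=\mu\tilde\Phi\circ\Sigma^{-1}$ differs from the uniformizing map of Lemma \ref{period} by a univalent map commuting with $T_\mu$. After adding a constant, it is therefore a conjugacy from $F$ to an action $G$ of period $\mu$.

We have $\theta_j\to\lambda_j/\mu$ as $v\to+\infty$. Suppose that $|\theta_j(w(v))|\le3$ for $v\ge v_0$. By \eqref{ratio}, $\tilde F_j$ is defined near this part of the curve, and it commutes with $\tilde F_1$ by analytic continuation. So $\tilde\Phi\circ\tilde F_j-\tilde\Phi$ is a holomorphic function on the part $v>v_0$ of $\mathcal C$. It is bounded by $5$ and tends to $\lambda_j/\mu$ at the upper end. By the Schwarz lemma its modulus is at most $3/2$ for $v>v_0+C$. There $|\theta_j|\le2$, and \eqref{ratio} gives $|\theta_j(w(v_0))|<3$. This proves (a) by continuity. It also shows that $(G_{\lambda_j}-\id)/\mu$ is holomorphic and bounded by $5$ on the whole part $v>-\ell$ of $\mathcal C$.

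If $\ell=+\infty$, then $\mathcal C\simeq\bbC/\bbZ$, and $G_{\lambda_2}=T_{\lambda_2}$ by Liouville's theorem. Each $G_\lambda-T_\lambda$ then has the incommensurable periods $\mu$ and $\lambda_2$, so it vanishes. This is (b).

Finally, the closed curves $v=0$ and $v=-\ell$ have bounded diameter in the uniformized cylinder, and they bound an annulus of modulus at least $\ell/2$. This gives (c).
\end{pf}

\subsection{Long paths for holomorphic vector fields}

We use the Beurling--Nevanlinna theorem \cite[\S4.5]{Ran} in the following form. If $v$ is subharmonic in $\bbD$, $v\le M$ with $M\ge0$, and $\inf_{|\zeta|=s}v\le0$ for $0\le s<1$, then
\begin{equation}\label{BN}
v(\zeta)\le2M|\zeta|^{1/2}.
\end{equation}

Let $\xi(\zeta)=\zeta V(\zeta)$ be holomorphic on $\bbD$, with $V(0)=1$. Let $r$ be the largest radius such that $|V-1|\le1/10$ on $\bbD_r$. The linearizing coordinate $u=\zeta+O(\zeta^2)$, defined by $du/u=d\zeta/\xi$, is univalent on $\bbD_r$. The disk $B=\{|u|<r/2\}$ lies between $\bbD_{r/3}$ and $\bbD_{2r/3}$. A path in $\bbD$ is \emph{$\kappa$-admissible} if it consists of finitely many forward orbit segments of fields $\theta\xi$ with $|\arg\theta|\le\pi/2-\kappa$.

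\begin{lemma}\label{long}
Suppose that $r$ is small, $|\xi'|\le A$ and $0<\kappa\le r/A$. Then there is a $\kappa$-admissible path, starting on $\partial B$, along which $\Re\int d\zeta/\xi\ge r^{-1/3}$.
\end{lemma}

\begin{pf}
Put $M=r^{-1/3}$ and suppose that there is no such path. Let $U$ be the open set of endpoints of admissible paths starting in $B$, and put $f=1_U/\xi$. We shall turn $f$ into the gradient of a subharmonic function.

Let $E=(U\setminus B)\cap\bbD_{1/2}$. The $\xi$-orbit of a point of $E$ leaves $\bbD$ within time $M$. By Cauchy--Schwarz, the time integral of $|\xi|^2$ along it is at least $1/(4M)$. Integrate this over $E$ against the flow-invariant measure $|\xi|^{-2}dx\,dy$. We get
$$\frac1{4M}\int_E|f|^2\,dx\,dy\le\pi M.$$
Hence $\|f\|_{L^1(\bbD_{1/2})}\le CM$, and $f$ is square integrable near the nonzero zeros of $\xi$ in $\bbD_{1/2}$.

The function $1_U$ is nondecreasing along $\theta\xi$ for $\theta=e^{\pm i(\pi/2-\kappa)}$. Away from the zeros of $\xi$ we have $\bar\partial f=\overline{\xi\,\partial1_U}/|\xi|^2$, so $\Re(\bar\theta\,\bar\partial f)\ge0$ as a distribution. This inequality extends across the nonzero zeros in $\bbD_{1/2}$, because $f\in L^2$ there and points have zero capacity. At the origin $\bar\partial f=\pi\delta_0$. Therefore, on $\bbD_{0.4}$,
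$$\bar\partial f=\pi(\nu_1+i\nu_2),\qquad\nu_1\ge\delta_0,\qquad|\nu_2|\le\nu_1\tan\kappa,$$
for real measures $\nu_1,\nu_2$. Testing against a cutoff function shows that $\nu_1$ has mass at most $CM$. So $\nu_2$ has total variation at most $C\kappa M\le C/A$, and it is supported outside $U$.

Put $f_2(\zeta)=i\int d\nu_2(p)/(\zeta-p)$. Since $\bar\partial(f-f_2)$ is real, there is a real function $v$ on $\bbD_{0.4}$ with $2\partial v=f-f_2$. It is subharmonic, with $\Delta v=2\pi\nu_1$, and $\|\nabla v\|_{L^1}\le CM$.

Some orbit of $\xi$ goes from $\partial B$ to $\partial\bbD$ within time $C$. Indeed, if all of them survive for time $T$, then $u^{-1}$ extends univalently to the disk of radius $e^Tr/2$. Koebe's theorem then gives $|V-1|\le1/10$ on a disk of radius $ce^Tr$, so $T\le C$. Continue this orbit backwards to $0$, stop it when it first leaves $\bbD_{0.4}$, and call it $\Sigma$. Normalize $v$ to vanish at $\Sigma\cap\partial B$.

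The total curvature of $\Sigma$ is the time integral of $|\Im\xi'|$, which is at most $CA$. So $\arg(\zeta-p)$ changes by at most $CA$ along any subarc of $\Sigma$, for every $p\notin\Sigma$. It follows that $|\Re\int f_2\,d\zeta|\le C$ on these subarcs. Thus $v\le C$ on $\Sigma$, and $v\ge-C$ where $\Sigma$ meets the circle $|\zeta|=r/4$. On this circle $|\nabla v|\le C/r$. Since $\nu_1\ge\delta_0$, we deduce that
\begin{equation}\label{mean}
\text{the mean of $v$ on }|\zeta|=s\text{ is at least }\log(s/r)-C\qquad(r/4\le s<0.4).
\end{equation}

Let $m=\sup_{\bbD_{0.3}}v\ge0$, and let $\bar v$ be the mean of $v$ on $\bbD_{0.01}$. Poincar\'e's inequality and subharmonicity give $m\le\bar v+CM$. By \eqref{BN},
$$v(\zeta)\le C+2m(|\zeta|/0.3)^{1/2}.$$
Hence $\bar v\le C+m/2$, and so $m\le CM$. But then $v\le C$ on the circle of radius $M^{-2}=r^{2/3}$. This contradicts \eqref{mean} when $r$ is small.
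\end{pf}

\subsection{Jumps create deep subgroups}

\begin{prop}\label{jump}
Let $X$ be a jump whose action is not linearizable, with time $t$, gain $\Delta$ and kernel $K$.
\begin{itemize}
\item[(a)] We have $|K|\le\exp(-e^{2t\Delta})$, and the next time in the orbit is at least $\exp(e^{3t\Delta})$.
\item[(b)] Let $\Lambda'\subset K$ be a direct summand of rank at least $3$ with a $t$-short basis, and let $\mu'$ be the largest absolute value of a basis element. Then there is a transition from $X$ to a state with group $\Lambda'$ and time $1/\mu'\ge\exp(e^{3t\Delta})$, whose level is at least $e^{t\Delta}$ below the height of the transition.
\end{itemize}
\end{prop}

\begin{pf}
Let $\mu'=\lambda_1',\dots,\lambda_r'$ be a $t$-short basis of a subgroup of $K$, with $r\ge2$ and $|\lambda_j'|\le\mu'$. Define $g_j$ and $g$ from this basis as in Lemma \ref{cyl}. Let $\mu$ and $h$ be the period and the height produced by the step from $X$, and put $h'=h(X,\mu')$.

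By \eqref{schwarz}, $\mu\le10e^{-2\pi t\Delta}$, and so $\mu'\le L(t)t^C\mu\le\mu^{2/3}$. Let $\Psi$ be the conjugacy which changes the period to $\mu'$ above $h'+5\eta$. Lemma \ref{compare}, applied to the step and to $\Psi^{-1}$, gives $h\le h'+C\eta$.

Put $\varepsilon=t\mu'$. Given a height $b$, we use the coordinate $\zeta=e^{2\pi it(z-ib)}$ and set $V=g/\mu'$, $\xi=\zeta V$. The equation $dz=g\,dw$ becomes $d\zeta=\xi\,d\tau$, with $\tau=2\pi i\varepsilon w$.

First take $b=b_0=y+\eta+2/t$. By \eqref{short}, Lemma \ref{cyl} applies with $\rho=1/t$, $x=0$ and $\delta=2te^{-\sqrt t}$. It shows that every orbit of $\xi$ issuing from $0$ leaves $\bbD$, and that $|g_j|\le3|g|$ on the union $W$ of these orbits.

The linearizing coordinate $u$ extends to $W$. For $0<s<1$, the function $\arg u$ takes all values on $W\cap\{|\zeta|=s\}$, and $|d\arg u|\le|d\zeta|/|\zeta V|$. Hence $|V|\le1$ at some point of this set, and at that point $|g_j|\le3\mu'$ for all $j$. Since $|g_j|\le1/t$ everywhere, \eqref{BN} gives
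\begin{equation}\label{growth}
\max_j|g_j|\le3\mu'\varepsilon^{-2|\zeta|^{1/2}}.
\end{equation}
So $V$ is bounded for $|\zeta|\le\log^{-2}(1/\varepsilon)$, and the Schwarz lemma yields
$$e^{-2\pi t(h'-b_0)}\ge c\log^{-2}(1/\varepsilon).$$
As $h'-b_0\ge0.99\Delta$, we obtain $\log(1/\mu')\ge\log(1/\varepsilon)\ge e^{3t\Delta}$. Taking the given basis of $K$, we get (a).

For (b), take $b=b_0+C/t$, with $C$ so large that \eqref{growth} gives $|g_j|\le3\mu'\varepsilon^{-1/100}$ on $\bbH_{b-2/t}$. In the new coordinate $|\xi'|\le C\varepsilon^{-1/100}$, and the radius $r$ of Lemma \ref{long} satisfies
$$c\log^{-2}(1/\varepsilon)\le r=e^{-2\pi t(h'-b)}\le e^{-6t\Delta}.$$
Apply that lemma with $\kappa=\varepsilon^{1/10}$, and precede the resulting path by the orbit of $\xi$ coming from $0$. Its lift is a path as in Lemma \ref{cyl}, with
$$\beta=\varepsilon^{-1/10},\qquad\delta=3\varepsilon^{99/100},\qquad\mu'\ell\ge e^{2t\Delta}/(2\pi t).$$
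Let $\Phi$ and $G$ be given by Lemma \ref{cyl}(c).

The point $z(0)$ has height $h'+O(1/t)$. Above it the path is almost vertical, and we may choose the lift to lie in $|\Re z|<1$. So $\Phi\circ\Psi$ commutes with $T_{\mu'}$ and is univalent on $\bbH_{h'+7\eta}/\mu'\bbZ$. By Koebe's theorem it is within $Ce^{-\eta/\mu'}$ of the identity above $h'+8\eta$. Hence $\Phi^{-1}$ satisfies the estimate required of a transition, and $\Im\Phi(z(0))\le h'+10\eta$. Reduce the other basis elements modulo $\mu'$. By Lemma \ref{cyl}(c), $G$ then defines a state with group $\Lambda'$ and level $h'-e^{t\Delta}$.
\end{pf}

\section{Linearization}

In this section all states have nonlinearizable actions, and all subgroups are direct summands of $\Gamma$. We extract ladders from orbits.

The \emph{weight} of a jump is $w=\min(\Delta,t)\ge t^{-1/3}$. By Lemma \ref{bounded}, the jumps of any orbit have infinite total weight. By Proposition \ref{jump}(a), successive jumps have times $t'\ge\exp\exp(t^{2/3})$. Moreover, for a jump with group $\Lambda$ and a $t$-short $\lambda\in\Lambda$,
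\begin{equation}\label{member}
\lambda\in K\iff|\lambda|<1/(2t).
\end{equation}
This follows by writing $\lambda$ in the basis of the state.

A \emph{run} is a finite sequence of successive jumps of one orbit. Its weight is the sum of their weights, and its kernel is the intersection of their kernels. This is the intersection of at most $d$ of the kernels, so it has a $t$-short basis, where $t$ is the last time in the run.

A ladder $\sigma$ is \emph{attached} to a jump of time $t$, weight $w$ and kernel $K$ if its target lies in $K$ and has a $t$-short basis, and if $\bar s(\sigma)\le t$ and $D(\sigma)\le e^{tw/2}$.

\begin{lemma}\label{extract}
Given a run with group $\Lambda$, kernel $\Lambda'$ and weight $W$, there is a ladder with source $\Lambda$, target containing $\Lambda'$ and gain at least $cW$. It is attached to a jump of the run, and it starts no earlier than the time of the first jump.
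\end{lemma}

\begin{pf}
We use induction on the corank of $\Lambda'$ in $\Lambda$. There are at most $d$ stages, so the constant $c$ may decrease at each.

Successive jumps have different kernels, by \eqref{member} applied to the largest basis element of the first kernel. So in corank one the run is a single jump, and Proposition \ref{jump}(a) gives a rung of gain $w/2$.

\smallskip
\emph{Blocks and shadows.} Suppose that the corank is at least two. Cut the run, from left to right, into maximal subruns whose kernels are strictly larger than $\Lambda'$. We call them blocks and number them $1,2,\dots$; there are at least two. Let $u_n$ be the time of the first jump of block $n$, and $w(n)$ the weight of the block.

Block $n$ together with the next jump has kernel $\Lambda'$. So $\Lambda'$ has a $u_2$-short basis. By \eqref{member}, whenever block $n+1$ exists,
\begin{equation}\label{wake}
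\lambda\in\Lambda\setminus\Lambda',\ \ \lambda\text{ is $u_n$-short}\quad\Longrightarrow\quad|\lambda|\ge1/(2u_{n+1}).
\end{equation}

Fix a block $b\ge2$, and put $\theta=C_1u_b^{-1/2}$, where $C_1$ is large compared with the constant in \eqref{ceil}. Then $\theta\le w(b)$. Put $b_0=b+1$, and let $b_{m+1}$ be the first block with $b_{m+1}\ge b_m+6$ such that the blocks $b_m+3,\dots,b_{m+1}-1$ have total weight at least $\theta$.

If $b_d$ exists, we call $b$ \emph{regular}, and its \emph{shadow} is $\{b,\dots,b_d\}$. Otherwise its shadow consists of all the blocks from $b$ on. Between $b_m$ and $b_{m+1}$, all but six blocks have total weight less than $\theta$. Hence:
\begin{itemize}
\item[$(*)$] If $w\ge w(b)$, the blocks of weight at most $w$ in the shadow of $b$ have total weight at most $(7d+2)w$.
\end{itemize}

\emph{The ladder of a regular block.} We claim that a regular block $b$ yields a ladder $\Lambda\to\Lambda'$ with gain at least $cw(b)$, start at least $u_b$ and end at most $u_{b_{d-1}}$.

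The induction hypothesis, applied to the block, gives a ladder $\sigma_0:\Lambda\to\Lambda_0\supsetneq\Lambda'$ with this gain and start. Suppose that we have $\sigma_m:\Lambda\to\Lambda_m\supsetneq\Lambda'$ with the same gain and start, attached to a jump $Y$. Suppose also that $Y$ is reached by a chain from the first jump of block $b$, and has time $p\le u_n$, where $n=b_m$. Let $w$ be the weight of $Y$.

By \eqref{wake} and Proposition \ref{jump}(a), every $\lambda\in\Lambda_m\setminus\Lambda'$ with $\|\lambda\|\le L(p)^C$ satisfies
\begin{equation}\label{window}
1/(2u_{n+2})\le|\lambda|\le\exp(-p^4).
\end{equation}
The same bounds hold for the largest absolute value $\mu$ of an element in a $p$-short basis of $\Lambda_m$. Recall also that $D(\sigma_m)\le\exp(p^3)$. There are three cases.

\emph{Case 1: $\Lambda'$ has corank one in $\Lambda_m$.} Complete a $u_2$-short basis of $\Lambda'$ to a basis of $\Lambda_m$ by an element $q^{-1}>0$ of norm at most $L(p)^C$. By \eqref{window} this is a splitting, and $q\le2u_{n+2}$. Since $\Lambda'$ lies in the kernels of block $n+3$, we have $|\Lambda'|\le\exp(-e^{q^2})$. So there is a rung $\tau:\Lambda_m\to\Lambda'$ of gain $D(\sigma_m)$, and $\sigma_m\tau$ is the required ladder.

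\emph{Case 2: $\Lambda_m$ has rank two and $\Lambda'=0$.} Let $Q=u_{n+3}$, and let $k(\lambda)$ be the coordinate of $\lambda$ along the period in the basis of the first jump of block $n+3$. Then $|Q\lambda-k(\lambda)|\le e^{-Q^3}\|\lambda\|$. By \eqref{window}, $k(\Lambda_m)=g\bbZ$ with $1\le g\le2Q\mu$. Lemma \ref{split} gives a splitting $\Lambda_m=\bbZ q^{-1}\oplus\bbZ\lambda$ with $\exp(p^3)\le q\le2Q$ and $|\lambda|\le e^{-q^2}$. So there is a terminal rung $\tau$ of gain $D(\sigma_m)$. By \eqref{wake} its end is at most $2u_{n+5}\le u_{b_{m+1}}$. Again $\sigma_m\tau$ is the required ladder.

\emph{Case 3: all other cases.} Now $\Lambda_m$ has rank at least three. Proposition \ref{jump}(b) gives a transition from $Y$ to a state $Z$ with group $\Lambda_m$, time $1/\mu\le u_{n+3}$ and
$$y(Z)\le\hat y(Z)-e^{pw}.$$
Here ceilings are taken from the first jump of block $b$.

Let $X$ and $X'$ be the first jumps of the blocks $n+3$ and $b_{m+1}$. Along their orbit, levels and ceilings differ by at most $Cu_b^{-1/2}$, and $y(X')\ge y(X)+\theta$. Let $Z'$ be the first state in the orbit of $Z$ with $t(Z')\ge t(X')$. By \eqref{ceil} and the choice of $C_1$,
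$$\hat y(Z')\ge\hat y(X')-Cu_b^{-1/2}>\hat y(X)+Cu_b^{-1/2}\ge\hat y(Z).$$
So some step between $Z$ and $Z'$ has height greater than $y(Z)+e^{pw}$. The jumps in the orbit of $Z$ with times less than $u_{b_{m+1}}$ therefore have total gain at least $e^{pw}-1$. Their times exceed $e^{pw}$, so they form a run of weight at least $e^{pw}-1$.

The kernel of this run contains $\Lambda'$. Indeed, its times lie between $u_2$ and the last time of the original run, and the $u_2$-short basis of $\Lambda'$ lies in the last kernel of the original run. So \eqref{member} applies.

The new run has smaller corank than the original one. By induction it gives a ladder $\tau:\Lambda_m\to\Lambda_{m+1}\supset\Lambda'$, attached to one of its jumps, with
$$H(\tau)\ge c(e^{pw}-1)\ge e^{pw/2}\ge D(\sigma_m),\qquad s(\tau)\ge1/\mu\ge\exp(p^3).$$
Put $\sigma_{m+1}=\sigma_m\tau$. If $\Lambda_{m+1}=\Lambda'$ we are done, and otherwise we repeat. The rank drops each time, so the process stops after at most $d-1$ stages. This proves the claim.

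\smallskip
\emph{Selecting the blocks.} Choose a regular block $b$ of largest weight. Discard all regular blocks whose shadows meet that of $b$, and repeat with the remaining ones. The blocks discarded at one stage lie in the shadow of $b$ or in the shadow of the leftmost of them. By $(*)$ their total weight is at most $(14d+4)w(b)$.

The chosen blocks have disjoint shadows, so their ladders are ordered by $\prec$. If $t$ is the last time in the run, the last of these ladders satisfies $\exp(\bar s^{\,3})\le t$, while $|\Lambda'|\le e^{-t}$ by Proposition \ref{jump}(a). So their sum is defined, and it is attached to the last jump. We have shown:
\begin{itemize}
\item[$(**)$] If there are regular blocks, there is a ladder $\Lambda\to\Lambda'$, starting after the first jump and attached to the last, whose gain is at least $c$ times their total weight.
\end{itemize}

If the regular blocks carry half of the weight $W$, this proves the lemma. Otherwise, note that the remaining blocks consist of block $1$ and of blocks in the shadow of the first nonregular block $b\ge2$. By $(*)$, some block has weight at least $W/(14d+6)$. Apply the induction hypothesis to that block.
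\end{pf}

\begin{pf}[Proof of Theorem \ref{suff}]
Suppose that the germs are not linearizable. Take a state with group $\Gamma$ whose action is conjugate to their lift. Consider longer and longer runs in its orbit, all beginning with the same jump, whose time can be taken arbitrarily large.

A nonzero element of $\Gamma$ lies in only finitely many kernels. So long runs have kernel $0$, and their partitions into blocks stabilize. The total weight of the orbit is infinite, so each fixed block $b\ge2$ is regular once the run is long enough. By $(**)$ there are ladders $\Gamma\to0$ with arbitrarily large start and gain. Hence $\cA(\alpha_1,\dots,\alpha_N)=+\infty$.
\end{pf}

\section{Nonlinearizable commuting germs}

We now realize ladders by inverse renormalization. A subgroup $\Lambda$ is \emph{$t$-flat above $y$}, for an action $G$, if $|G_\lambda-T_\lambda|\le1/L(t)$ on $\bbH_y$ for all $t$-short $\lambda\in\Lambda$. For a ladder $\sigma$, let $\eta(\sigma)=10\sum q^{-1/2}$, summed over the frequencies of its rungs.

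\begin{prop}\label{realize}
Let $\sigma:\Lambda\to\Lambda'$ be a ladder with large start $s$, gain $H$ and depth $D$, and put $E=\exp(\bar s(\sigma)^3)$. Let $\Lambda^*\subset\Lambda'$ satisfy $|\Lambda^*|\le e^{-E}$. Let $t\ge E$, and let $G$ be an action for which $\Lambda$, $\Lambda'$, $\Lambda^*$ are $t$-flat above $b$, $b-\sqrt D$, $b-\sqrt E$ respectively. Put $b'=b-H/30+\eta(\sigma)$.

Then there is a conjugacy $\Psi$ from $G$ to an action $F$ of period $1/s$ with the following properties.
\begin{itemize}
\item[(a)] For $F$, the groups $\Lambda$ and $\Lambda^*$ are $s$-flat above $b'$ and $b'-s$ respectively.
\item[(b)] A subgroup which is $t$-flat for $G$ above some $y\ge b$ is $s$-flat for $F$ above $y+\eta(\sigma)$.
\item[(c)] Suppose that $\sigma$ is a single rung, terminal or not, of frequency $q$. Then $|\Psi-\id|+|\Psi'-1|\le e^{-\sqrt q}$ on $S(2,b+5q^{-1/2})$. Moreover there is $v\ge b$, depending only on $b$ and $q$, such that $|\Psi-\id|\le1/q$ on $S(2,v)$ and $|\Psi'(iv+i/(10q))-1|\ge1/20$.
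\end{itemize}
\end{prop}

We call $b$ the \emph{base} of the construction.

\begin{pf}
\emph{A single rung.} Put $\gamma=1/q$, $\eta=q^{-1/2}$ and $R^*=e^{5\pi q^2}$. After a vertical translation, assume that $b=-2\eta$. Call a quantity \emph{negligible} if it is at most $\exp(-e^{cq^3})$. This property is preserved under multiplication by $\exp(e^{Cq^2})$. Both $1/L(t)$ and $|\Lambda^*|$ are negligible.

For a terminal rung $\Lambda=\bbZ\gamma\oplus\bbZ\lambda$, the ratio $1/(|\lambda|L(t))$ is negligible too. So we may first use Lemma \ref{period} to make $G_\lambda=T_\lambda$. This changes the maps considered below by negligible amounts, and raises their domains by at most $\eta$.

In both cases, apply Lemma \ref{period} to $\gamma$. We get an action $\tilde G$ of period $\gamma$, and a conjugacy $\Psi_0$ from $\tilde G$ to $G$ which is negligibly close to the identity on $S(2R^*,-\eta/2)$. For $q$-short $\lambda\in\Lambda$, the function $\tilde G_\lambda-T_\lambda$ is negligible on $\bbH_{-\eta/3}$.

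Our model is the multivalued function $\phi=(2\pi iq)^{-1}\log u(\zeta)$, where
$$u(\zeta)=e^\zeta-1\ \text{ for a rung (L1)},\qquad u(\zeta)=\frac{\zeta}{1-\zeta/4}\ \text{ for a terminal rung}.$$
Let $\Omega_-=\{\Re\zeta<3\}$ and $\Omega_+=\{\Re\zeta>1\}$. On $\Omega_-$ we have $\Im\phi\ge-1/q$, and the branches of $\phi$ differ by multiples of $\gamma$. Fix a branch with $|\phi|\le|\zeta|$ on $\Omega_+$ in the first case, and on $\Omega_+\cap\Omega_-$ in the second.

Let $\lambda$ be a $q$-short element of $\Lambda'$, or the element $\lambda$ of a terminal rung, and put $R=e^{qH/4}$. We also treat the $q$-short elements of $\Lambda^*$, and for these we put $R=R^*$. Define maps $f_\lambda^\pm$, close to the identity, on $\Omega_\pm\cap\bbD_R$ by
$$\phi\circ f_\lambda^-=\tilde G_\lambda\circ\phi,\qquad\phi\circ f_\lambda^+=G_\lambda\circ\phi.$$
The first equation makes sense, also at the zeros of $u$, because $\tilde G_\lambda$ commutes with $T_\gamma$. For a rung (L1) the second makes sense because $R=D^{1/4}<\sqrt D$, respectively $R^*<\sqrt E$. For a terminal rung $G_\lambda=T_\lambda$, so $f_\lambda^+$ is the M\"obius map with $u\circ f_\lambda^+=e^{2\pi iq\lambda}u$.

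On $\bbD_R$ we have $|u/u'|\le M$, where $M=2e^R$ in the first model and $M=R^2$ in the second. So $|f_\lambda^\pm-\id|$ is at most $CqM|\lambda|$ plus a negligible term. For the three kinds of elements we have, respectively, $|\lambda|\le L(q)e^{-D}$, $|\lambda|\le e^{-qH}$, and $|\lambda|$ negligible. In each case
$$|f_\lambda^\pm-\id|\le e^{-q/3}.$$

Define $\tau$ on $\Omega_+\cap\Omega_-\cap\bbD_{R^*}$ by $\phi\circ\tau=\Psi_0\circ\phi$. It is negligibly close to the identity, and $\tau\circ f_\lambda^-=f_\lambda^+\circ\tau$. Use a cutoff in $\Re\zeta$ to obtain a map $\tilde\tau$ equal to $\id$ for $\Re\zeta<1.5$ and to $\tau$ for $\Re\zeta>2.5$.

Let $W$ be the principal solution of the Beltrami equation whose coefficient is that of $\tilde\tau^{-1}$, extended by zero. This coefficient is negligible and has support in a disk of radius $2R^*$, so $W-\id$ is negligible \cite[Ch.~V]{Ah}. The maps $\chi_-=W\circ\tilde\tau$ on $\Omega_-\cap\bbD_{R^*}$ and $\chi_+=W$ on $\{\Re\zeta>2.6\}$ are holomorphic. They satisfy $\chi_-=\chi_+\circ\tau$ for $2.7<\Re\zeta<3$. Compose both with an affine map so that $\chi_-(0)=0$ and $\chi_-'(0)=1$. They remain negligibly close to the identity on $\bbD_{R^*}$.

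The maps $\chi_\pm\circ f_\lambda^\pm\circ\chi_\pm^{-1}$ now glue to a holomorphic map $f_\lambda$ on $\bbD_{R/2}$. It fixes $0$ and is within $2e^{-q/3}$ of the identity. Define $\Psi_1$, asymptotic to the identity, by
$$e^{2\pi iq\Psi_1(w)}=\chi_-\big(u^{-1}(e^{2\pi iqw})\big),$$
and put $F=\Psi_1\tilde G\Psi_1^{-1}$ and $\Psi=\Psi_1\circ\Psi_0^{-1}$. Then $F$ has period $\gamma$, and $F_\lambda$ is a lift of $f_\lambda$ under $e^{2\pi iqz}$. So $|F_\lambda-T_\lambda|\le e^{-q/4}$ above the height $-(2\pi q)^{-1}\log(R/2)$. Every $q$-short element of $\Lambda$ is a word of length at most $L(q)^C$ in $\gamma$ and these elements. This proves (a).

On $S(R^*,\eta)$ we have $\Psi-\id=O(e^{-2\pi\sqrt q})$, and likewise for $\Psi'-1$. This gives (b) and the first part of (c). For the second part, put $U=e^{2\pi iqw}$. Where $|U|\le1/2$, the derivative $\Psi'(w)$ is negligibly close to
$$\frac{U}{(1+U)\log(1+U)},\qquad\text{respectively}\qquad\frac1{1+U/4}.$$
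At $U=1/4$ both differ from $1$ by more than $0.058$. So we may take $v=(\log4)/(2\pi q)-1/(10q)$.

\smallskip
\emph{Products.} Let $\sigma=\sigma_1\sigma_2$, with intermediate group $\Lambda_1$. Apply the proposition to $\sigma_2$ with base $b$, and put $b_1=b+\eta(\sigma_2)$. For the resulting action, $\Lambda$, $\Lambda_1$ and $\Lambda^*$ are $s(\sigma_2)$-flat above
$$b_1,\qquad b_1-D(\sigma_1)/30,\qquad b_1-s(\sigma_2)$$
respectively. Since $D(\sigma_1)$ is large and $\sigma_1\prec\sigma_2$, we can apply the proposition to $\sigma_1$ with base $b_1$. This gives (a) and (b).

\smallskip
\emph{Sums.} Let $\sigma$ be the sum of $\sigma_1\prec\dots\prec\sigma_n$. Here $D=E$ and $|\Lambda'|\le e^{-E}$, so we may replace $\Lambda^*$ by the larger group $\Lambda'$. Apply the proposition to $\sigma_n,\dots,\sigma_1$ in turn, using the level $b'$ of each application as the base of the next. After the application to $\sigma_j$, the group $\Lambda'$ is flat down to $s(\sigma_j)\ge\exp(\bar s(\sigma_{j-1})^3)$ below the new base. This is enough for the next application. The gains and the losses $\eta(\sigma_j)$ add up, which gives (a) and (b).
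\end{pf}

\begin{pf}[Proof of Theorem \ref{nec}]
Choose ladders $\sigma_1\prec\sigma_2\prec\cdots$ from $\Gamma$ to $0$, each of gain at least $60$, with $s(\sigma_1)$ large. Let $q_1<q_2<\cdots$ be the frequencies of all their rungs.

Apply Proposition \ref{realize} to the sum of $\sigma_1,\dots,\sigma_n$ and to the action by translations, with the base chosen so that $b'=0$. We obtain an action $F^n$ of period $1/q_1$, for which $\Gamma$ is $q_1$-flat above $0$. By Montel's theorem and \eqref{schwarz}, a subsequence converges to an action $F$, in the sense that each $F^n_\lambda$ converges on some fixed half-plane. We show that $F$ is not linearizable.

The action $F^n$ is obtained by performing the construction for the rungs one at a time, from the last to the first. The base $b_j$ used for the $j$th rung does not depend on $n$. The last rung of $\sigma_n$ has base at least $n$, so $\sup b_j=+\infty$.

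Call $j$ a \emph{record} if $b_j\ge b_m+10q_m^{-1/2}$ for all $m<j$. Starting from any $j$ and passing repeatedly to an index $m$ which violates this inequality, we reach a record whose base is at least $b_j-1$. So the bases of records are unbounded.

Let $j$ be a record and $n$ large. The action to which the $j$th rung is applied has period $\gamma=1/q_{j+1}$. Let $\Psi^n$ be the composite conjugacy from this action to $F^n$. By Proposition \ref{realize}(c) there is $v\ge b_j$, independent of $n$, such that
$$|\Psi^n-\id|\le1/10\ \text{ on }S(1,v),\qquad|(\Psi^n)'(z_j)-1|\ge1/25,$$
where $z_j=iv+i/(10q_j)$. A limit $\Psi$ of the maps $\Psi^n$ has the same properties, and $\Psi\circ T_\gamma=F_\gamma\circ\Psi$ near $+i\infty$.

Suppose that $\Theta$ conjugates $F$ to the translations. Then $\Theta-\id$ is periodic, so $|\Theta-\id|+|\Theta'-1|\le1/100$ on some half-plane. Choose the record $j$ so that this half-plane contains $\bbH_{b_j-1}$. The function $\Theta\circ\Psi-\id$ is bounded and $\gamma$-periodic on $S(1,v)$, and $z_j$ lies $q_{j+1}/(10q_j)$ periods above the base. By the Schwarz lemma its derivative at $z_j$ is exponentially small. Hence $|\Psi'(z_j)-1|\le1/50$, a contradiction.

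By Lemma \ref{period}, $F$ is conjugate to an action of period $1$. Its generators project to the required germs.
\end{pf}

\section{Appendix}

We first compare $\cA$ with the classical series. Put
$$\omega(m)=\min_{1\le Q\le m}\max_j\dist(Q\alpha_j,\bbZ),\qquad\ell_n=2^{-n}\log\log\frac e{\omega(2^n)}.$$
The simultaneous Brjuno condition is $\sum2^{-n}\log(1/\omega(2^n))<+\infty$.

For an integer $Q$, let $k_Q:\Gamma\to\bbZ$ be the homomorphism which sends each of $1,\alpha_1,\dots,\alpha_N$ to an integer nearest to its product with $Q$.

\begin{prop}
If $\sum\ell_n<+\infty$, then $\cA=0$. If $\limsup\ell_n>0$, then $\cA=+\infty$.
\end{prop}

\begin{pf}
The gain of a ladder with source $\Gamma$ is the sum of the gains of its rungs with source $\Gamma$. For such a rung, $q\lambda$ is within $qL(q)^C\exp(-e^{qH})$ of an integer for $\lambda=1,\alpha_1,\dots,\alpha_N$. Rounding $q$ to an integer, we get $H\le C\ell_n$, where $2q\le2^n<4q$. Different rungs give different $n$. This proves the first statement.

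In the second case there are $a>0$ and infinitely many $Q$ with $\max_j\dist(Q\alpha_j,\bbZ)\le\exp(-e^{aQ})$. Fix a subgroup $\Lambda$ of rank at least two, and write $k_Q(\Lambda)=g\bbZ$. For large $Q$ we have $g\ne0$, and $Q/g\to\infty$ because the ratio of two basis elements is irrational. So Lemma \ref{split} gives rungs of gain $a/4$ with arbitrarily large frequency. In rank two it gives terminal rungs of any prescribed gain. Using products and sums, we see by induction on the rank that $\Lambda$ has ladders to $0$ with arbitrarily large start and gain.
\end{pf}

\begin{pf}[Proof of Theorem \ref{ack}]
\emph{Existence.} We construct integer vectors $k_n\in\bbZ^d$, regarded as linear forms on $\bbZ^d$, with first coordinates $Q_n$. Start from any $k_0$ with $Q_0$ large. Given $k_n$, put
$$M=\exp\big(20e^{Q_n\varphi(Q_n)}\big),$$
and choose $k=k_{n+1}$ in a cube of integer side $S\approx M^{9/10}$ centred near $Mk_n/Q_n$. Then $k_n/Q_n$ converges to a vector $(1,\alpha_1,\dots,\alpha_N)$ which satisfies (T1).

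For a large constant $C_1$ we can also arrange that
\begin{equation}\label{gcd}
0<\gcd\big(k(\lambda_1),k(\lambda_2)\big)\le B^{C_1}
\end{equation}
for all independent $\lambda_1,\lambda_2\in\bbZ^d$ of norm at most $B$, whenever $2\le B\le Q_{n+1}^{1/C_1}$.

To see this, choose $k$ at random and fix such a pair. It has a nonzero $2\times2$ minor of size at most $2B^2$. So a given $g\le S$ divides both values with probability at most $8B^2/g^2$. If some $g>S$ divides both, then $k(m_1\lambda_1+m_2\lambda_2)=0$ for a nonzero integer vector $(m_1,m_2)$ of size at most $CBM/S$. This has probability at most $CB^2M^2/S^3$. Hence \eqref{gcd} fails with probability at most $8B^{2-C_1}+CB^2M^{-7/10}$. The sum of these bounds over the at most $(3B)^{2d}$ pairs, and over the integers $B$ in the range, is less than $1$ if $C_1$ is large.

A rational relation $\lambda$ among $1,\alpha_1,\dots,\alpha_N$ would satisfy $k_n(\lambda)=0$ for all large $n$. This contradicts \eqref{gcd} for the pair formed by $\lambda$ and the first basis vector.

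To check (T2), suppose that $|q\lambda_j-n_j|\le\delta\le1/10$ for $j=1,2$, with $(n_1,n_2)\ne0$. The element $\lambda=n_2\lambda_1-n_1\lambda_2$ has $|\lambda|\le CB\delta$ and $\|\lambda\|\le CB^2q$. Let $n\ge1$ be minimal with $Q_n\ge4B^{C_1}q$. If $k_n(\lambda)=0$, then $(k_n(\lambda_1),k_n(\lambda_2))$ is a multiple of $(n_1,n_2)$ by a factor at least $Q_n/(2q)$, contrary to \eqref{gcd}. So $k_n(\lambda)\ne0$, and $|\lambda|\ge1/(2Q_n)$. By minimality of $n$ we have $\log\log Q_n\le B^Cq\varphi(q)$, and (T2) follows.

\smallskip
\emph{Convergence of the series implies $\cA=0$.} Consider a rung (L1) of frequency $q$ and target $\Lambda'$. Suppose that its source has rank at least two and a basis of norm at most $B$, where $2\le B\le L(q)$. Apply (T2) to two basis elements, one of them outside $\Lambda'$. We get
\begin{equation}\label{upper}
qH\le\log\log(1/|\Lambda'|)\le B^Cq\varphi(q).
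\end{equation}
In a ladder $\Gamma\to0$, each source is either $\Gamma$ or the target of an earlier rung of frequency $q_0$. In the latter case $B=L(q_0)$ and $q\ge\exp(q_0^3)$. So the right side of \eqref{upper} is at most $q^2$, and sums with nonzero target cannot occur.

Products are associative. Hence every ladder to $0$ which occurs, with a source of rank at least three, consists of one or more summands $\rho\tau$, where $\rho$ is a rung and $\tau$ is a ladder to $0$.

We claim that if $\rho$ has frequency $q$ and a target of rank $r\ge2$, then $\bar s(\tau)\ge A_r(\lceil q\rceil)$. For $r=2$ this follows from $\rho\prec\tau$. For $r\ge3$, the gain of $\tau$ is at least $e^{\sqrt q}$, while each summand of $\tau$ gains at most $L(q)^C$ by \eqref{upper}. So $\tau$ has at least $\lceil q\rceil$ summands. By induction the $j$th of them ends no earlier than $A_{r-1}^{\circ j}(1)$, which proves the claim.

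Now let a ladder $\Gamma\to0$ start after $A_{N+1}(n_0)$. By the claim, its $j$th summand starts after $A_{N+1}(n_0+j-1)$. By \eqref{upper} the total gain is at most $C\sum_{n\ge n_0}\varphi(A_{N+1}(n))$, which tends to $0$ as $n_0\to\infty$.

\smallskip
\emph{Divergence of the series implies $\cA=+\infty$.} By (T2), a nonzero element of norm at most $B$ has absolute value at least $\exp(-e^{B^C})$. Let $x$ be a large integer, and let $\Lambda$ have rank $r\ge2$ and a basis of norm at most $x$. By (T1) there is $Q=Q_n$ with $\exp\exp\exp x\le Q\le A_2^{\circ C}(x)$. Then $k_Q(\Lambda)=g\bbZ$ with $1\le g\le CxQ$.

Apply (T2) at the least integer multiple $q'\ge1$ of $Q/g$, and compare with (T1). We get $x^Cq'\ge Q\varphi(Q)-1\ge cQ^{3/4}$, and hence $Q/g\ge Q^{2/3}$. So Lemma \ref{split} gives a rung with source $\Lambda$, frequency $q\in[Q^{2/3}/2,2Q]$ and gain $\varphi(Q)/2$. If $r=2$, it also gives a terminal rung of gain $x$, whose end is at most $A_2^{\circ C}(x)$.

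We prove the following by induction on $r$, with constants depending on $r$. In each statement we assume that $\varphi\ge1/x$ on the interval which appears.
\begin{itemize}
\item[(i)] If $r\ge3$, there is a ladder $\Lambda\to0$ which starts and ends in $[x,A_{r-1}^{\circ C}(x)]$ and has gain $\varphi(Q)/2$, for some $Q$ in this interval.
\item[(ii)] There is a ladder $\Lambda\to0$ which starts and ends in $[x,A_r^{\circ C}(x)]$ and has gain at least $x$.
\end{itemize}
The terminal rung gives (ii) for $r=2$. For (i), multiply the rung above by the ladder which (ii) gives for its target, with $\lceil\exp(q^3)\rceil$ in place of $x$. For (ii) with $r\ge3$, add $2x^2$ ladders given by (i) in successive intervals. The sum ends before
$$A_{r-1}^{\circ Cx^2}(x)\le A_r(Cx^2+x)\le A_r^{\circ2}(x).$$

Finally, the terms of the series with $\varphi(A_{N+1}(n))\ge n^{-2}$ have infinite sum. For each such large $n$, apply (i) to $\Gamma$ with $x=A_{N+1}(n-C)\ge n^2$. We get a ladder $\Gamma\to0$ of gain at least $\varphi(A_{N+1}(n))/2$, which starts and ends in $[A_{N+1}(n-C),A_{N+1}(n)]$. If $n$ is restricted to one residue class modulo $C+3$, these ladders are ordered by $\prec$. For some residue class their gains have infinite sum, so $\cA=+\infty$.

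The theorem now follows from Theorems \ref{suff} and \ref{nec}.
\end{pf}

\end{document}
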